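\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\orb}{{\mathrm{orb}}}

\begin{document}

\title[The number of cusps in weighted projective planes]
{Rational cuspidal curves in weighted projective planes have at most four singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complex algebraic curve homeomorphic to the projective line in a weighted projective plane has at most four singular points, including those at singular points of the plane. The bound is attained in every plane $\PP^2_{(1,a,b)}$. With a suitable notion of cusp, it holds in any normal projective surface which is a rational homology manifold with the Betti numbers of~$\PP^2$. For the ordinary projective plane this is a theorem of Koras and Palka, of which we obtain a new and short proof. An explicit curve with five cusps in $\PP^1\times\PP^1$ shows that the condition on the second Betti number cannot be removed.
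\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the number of singular points of a rational cuspidal curve, that is, a complex algebraic curve homeomorphic to~$\PP^1$, when the ambient surface is allowed to be singular.

For curves in $\PP^2$ the problem has a long history. Orevkov and Zaidenberg~\cite{OZ} bounded the number of cusps under a rigidity assumption. Tono~\cite{Tono} proved that there are at most eight, Palka~\cite{Palka} lowered the bound to six, and Koras and Palka~\cite{KP} reached the optimal value, four, by a detailed analysis of the possible runs of a minimal model program. Less is known for other surfaces. Moe~\cite{Moe1} obtained the bound fourteen for Hirzebruch surfaces. Both her result and Tono's come from an estimate for the number of twigs in the boundary of a smooth open surface, which also applies to curves containing all the singular points of the ambient surface, but is far from sharp. We are not aware of an optimal bound for any singular weighted projective plane.

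We show that a rational cuspidal curve in a weighted projective plane has at most four singular points (Corollary~\ref{cor:wpp}). The toric structure plays no role. The result follows from Theorem~\ref{thm:main}, which bounds by four the number of cusps in any rational homology projective plane. Such a surface may have many singular points and need not be rational. The precise definitions are given in~\S\ref{sec:cusps}. The main new difficulty is that the exceptional divisor over a cusp no longer contracts to a smooth point, so the numerical properties of Puiseux pairs used in the plane are not available. Our proof uses neither these properties nor the theorem of Koras and Palka.

Let $D$ be the total transform of the curve in an embedded resolution. Following Palka~\cite{PalkaCN,Palka}, we study the divisor $2K+D$. In section~\ref{sec:adjoint} we prove that it is effective if there are five cusps. The argument is a variant of the adjunction process in the theorem of Coolidge and Kumar--Murthy~\cite{KuMu}, arranged so that all the surfaces are smooth and no cusp can disappear. In section~\ref{sec:bound} we prove that it cannot be effective. As in~\cite{OZ,Tono,PalkaCN}, we estimate the positive part of $K+D$ in terms of twigs. We use Langer's orbifold Bogomolov--Miyaoka--Yau inequality~\cite{Langer} with coefficient $\frac12$ on the last exceptional curve of each cusp. The resulting inequality leaves only one type of configuration, and this would produce a K3 surface of Picard number at least~$21$.

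Section~\ref{sec:examples} contains examples. A monomial birational transformation gives a curve with four singular points in every $\PP^2_{(1,a,b)}$. We do not determine which of the other weighted projective planes contain such a curve. Finally, we discuss Moe's conjecture~\cite{Moe1,Moe2} that the bound four also holds in Hirzebruch surfaces. It is true for curves meeting the negative section in at most one point, and false in general.

\section{Cuspidal curves in rational homology projective planes}\label{sec:prelim}

All varieties are defined over~$\CC$. We write $e(\cdot)$ for the topological Euler characteristic and $K$ for the canonical divisor of the surface under consideration. A \emph{$(-m)$-curve} is a smooth rational curve of self-intersection~$-m$. An irreducible curve keeps its name under birational transformations which do not contract it.

\subsection{Cusps at singular points of a surface}\label{sec:cusps}

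A \emph{rational homology projective plane} is a normal projective surface $Y$ with $b_1(Y)=0$ and $b_2(Y)=1$ such that the links of its singular points are rational homology spheres. Weighted projective planes are examples. Let $\tilde Y\to Y$ be the minimal resolution whose exceptional divisor has simple normal crossings. By the condition on the links, the fiber over each singular point is a tree of smooth rational curves. Hence $b_1(\tilde Y)=0$ and $H^2(\tilde Y;\Q)$ is spanned by the exceptional curves and the pull-back of an ample class. In particular $q(\tilde Y)=p_g(\tilde Y)=0$.

\begin{defn}\label{def:cusp}
An irreducible curve $C\subset Y$ is \emph{rational cuspidal} if its normalization is a bijection $\PP^1\to C$. A point $y\in C$ is a \emph{cusp} if the reduced preimage of $C$ in $\tilde Y$ fails to have normal crossings at some point over~$y$.
\end{defn}

\begin{rem}\label{rem:cyclic}
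If $Y$ is smooth at $y$, or has a cyclic quotient singularity there, then $y$ is a cusp if and only if it is a singular point of~$C$. This is clear in the first case. In the second, the maximal ideal of $y$ generates the ideal of the reduced exceptional divisor. The multiplicity of $C$ at $y$ is therefore the intersection number of this divisor with the strict transform of~$C$.
\end{rem}

\begin{notation}\label{ntc:X}
Let $C\subset Y$ be a rational cuspidal curve with cusps $y_1,\dots,y_n$. Let $X\to\tilde Y$ be the shortest sequence of blow-ups after which the reduced preimage $D$ of $C$ has simple normal crossings. Let $E$ be the reduced preimage of the singular points of $Y\setminus C$, and put $G:=D+E$. We denote by $T_i\subset D$ the preimage of $y_i$ and by $Q_i\subset T_i$ the exceptional curve of the last blow-up over~$y_i$.
\end{notation}

The divisor $G$ is a disjoint union of trees of smooth rational curves, and $D$ is one of them. It has $b_2(X)$ irreducible components. Since $b_2(Y)=1$, the numerical pull-back of $C$ is nef and big, and so $D$ is big. Each $T_i$ is negative definite.

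As $C$ has a single branch at $y_i$, each exceptional curve of $X\to\tilde Y$ over $y_i$, other than $Q_i$, contains the center of the next blow-up. The last center is an ordinary triple point of the preimage of~$C$. Thus $Q_i$ is a $(-1)$-curve which meets $C$ and exactly two other components of~$D$. By the minimality of $\tilde Y$, if $n\geq3$ then
\begin{equation}\label{eq:minimal}
\text{every $(-1)$-curve in $G$ meets at least three other components of $G$.}
\end{equation}

\subsection{Twigs}\label{sec:twigs}

We recall some standard notions, see~\cite[\S3 and \S6]{Fujita}. Assume $n\geq3$. A \emph{tip} of $D$ is a component which meets only one other component. A \emph{twig} is a chain $T=\Gamma_1+\dots+\Gamma_k\subset D$ such that $\Gamma_1$ is a tip and each $\Gamma_j$, $j>1$, meets exactly two other components of~$D$. It is \emph{attached} to the component of $D-T$ which meets~$\Gamma_k$. The maximal twigs are pairwise disjoint. By~\eqref{eq:minimal} their components have self-intersection at most~$-2$.

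Let $\det(\cdot)$ denote the determinant of minus the intersection matrix, with $\det(0)=1$, and set
\[
d_T:=\det(T),\qquad q_T:=\det(T-\Gamma_1),\qquad q'_T:=\det(T-\Gamma_k).
\]
The \emph{bark} $N_T$ is the $\Q$-divisor supported on $T$ such that $K+D-N_T$ is orthogonal to the components of~$T$, that is, $N_T\cdot\Gamma_1=-1$ and $N_T\cdot\Gamma_j=0$ for $j>1$. By Cramer's rule its coefficient at $\Gamma_j$ is $\det(\Gamma_{j+1}+\dots+\Gamma_k)/d_T\in(0,1)$. Hence
\begin{equation}\label{eq:bark}
N_T^2=-\frac{q_T}{d_T},\qquad N_T\cdot D=-1+\frac1{d_T}.
\end{equation}
The contraction of $T$ produces a cyclic quotient singularity of order~$d_T$. It increases by $q'_T/d_T$ the self-intersection of the component to which $T$ is attached.

\subsection{Orbifold Euler numbers}\label{sec:orb}

Let $Z$ be a projective surface with quotient singularities and let $\sum_jB_j$ be a reduced divisor with smooth components. Assume that at each of its points either $Z$ is smooth and the divisor has normal crossings, or the pair is isomorphic to the quotient of $(\CC^2,\{x=0\})$ by a cyclic group acting freely outside the origin. Consider
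\[
\Delta=\sum_j(1-\beta_j)B_j,\qquad \beta_j\in\{0\}\cup\left\{\tfrac1m\ \middle|\ m\geq2\right\}.
\]
The pair $(Z,\Delta)$ is log canonical. Its \emph{orbifold Euler number} $e_{\orb}(Z,\Delta)$ is the integral, with respect to the Euler characteristic, of the function
\[
z\longmapsto\frac1{r(z)}\prod_{z\in B_j}\beta_j,
\]
where $r(z)$ is the order of the local fundamental group of $Z$ at~$z$. We need the following case of Langer's inequality, in which $K+\Delta$ is not assumed to be nef.

\begin{thm}[{\cite[Theorem 0.1]{Langer}}]\label{thm:langer}
If a positive multiple of $K+\Delta$ is effective, then $(K+\Delta)^2\leq3e_{\orb}(Z,\Delta)$.
\end{thm}

\section{Five cusps and the divisor $2K+D$}\label{sec:adjoint}

The goal of this section is to show that $|2K+D|\neq\emptyset$ if $n\geq5$. We will simplify the pair $(X,D)$ by contracting curves and deleting components of the boundary. For this we need a description of the cusps which survives both operations.

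\subsection{Marked pairs}

\begin{defn}\label{def:marked}
An \emph{$n$-marked pair} $(S,B)$ consists of a smooth projective rational surface $S$ and a connected reduced curve $B\subset S$, together with
\begin{enumerate}
\item a rational irreducible component $C$ of $B$;
\item $n$ distinct local branches $\gamma_1,\dots,\gamma_n$ of $C$;
\item reduced divisors $R_1,\dots,R_n\leq B-C$, possibly zero, no two of which have a common component.
\end{enumerate}
For each $i$ we require that $\gamma_i$ be singular or that $\gamma_i\cdot R_i\geq2$. We write $M:=2K+B$.
\end{defn}

Each singular branch contributes at least one to the arithmetic genus of~$C$. The adjunction formula therefore gives
\begin{equation}\label{eq:KBC}
(K+B)\cdot C=2p_a(C)-2+(B-C)\cdot C\geq2n-2.
\end{equation}

\begin{lem}\label{lem:operations}
Each of the following operations transforms an $n$-marked pair into an $n$-marked pair with the same value of $h^0(M)$:
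\begin{enumerate}
\item[(a)] contracting a $(-1)$-curve $L\neq C$ with $M\cdot L<0$;
\item[(b)] deleting from $B$ a $(-2)$-curve $L\neq C$ with $L\cdot(B-L)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be the contraction in~(a), and replace $B$, $\gamma_i$, $R_i$ by their direct images. If $\gamma_i$ is singular or $\gamma_i\cdot L\geq2$, then $\pi(\gamma_i)$ is singular. Otherwise $\gamma_i\cdot R_i\geq2$, and we claim that $\pi^*\pi_*R_i\geq R_i$ near the center of~$\gamma_i$. This is clear unless $L$ is a component of $R_i$ passing through this point. In that case $\gamma_i\cdot L=1$, so another component of $R_i$ passes through the same point, and its total transform contains~$L$. The claim follows, and it gives $\pi(\gamma_i)\cdot\pi_*R_i\geq2$. Moreover $M=\pi^*\pi_*M+aL$ with $a=-M\cdot L>0$, so $h^0(M)$ does not change.

In~(b) the curve $B-L$ is connected. At the center of $\gamma_i$ the curve $B$ has a singularity which is not a node, whereas $L$ meets $B-L$ only at a node. Hence $L$ does not pass through this center and can be removed from~$R_i$. Finally $M\cdot L=-1$, so every section of $M$ vanishes on~$L$.
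\end{proof}

\begin{lem}\label{lem:reduction}
Let $n\geq2$. After finitely many operations {\rm(a)} and {\rm(b)}, any $n$-marked pair satisfies one of the following conditions:
\begin{enumerate}
\item $M$ is nef;
\item $S$ is a Hirzebruch surface and $B\cdot F\leq3$ for the fibers $F$ of a ruling;
\item $S=\PP^2$ and $\deg B\leq5$.
\end{enumerate}
\end{lem}

\begin{proof}
Each operation decreases the sum of $b_2(S)$ and the number of components of~$B$, so we may assume that none can be applied. If $C^2<0$, then $K\cdot C\geq-1$, and $M\cdot C>0$ by~\eqref{eq:KBC}. Hence any irreducible curve $L$ with $L^2<0$ and $M\cdot L<0$ is different from~$C$.

Suppose that $M$ is not nef, and choose an extremal ray of the closed cone of curves on which $M$ is negative. If $K$ is negative on this ray, Mori's theorem~\cite[Theorem~1.28]{KM} gives (2), (3), or a $(-1)$-curve to which (a) applies.

Otherwise $B$ is negative on the ray. The ray is then spanned by a component $L$ of $B$ with $L^2<0$ and $K\cdot L\geq0$, and
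\[
0>M\cdot L=K\cdot L+2p_a(L)-2+L\cdot(B-L).
\]
Since $B$ is connected and $L\neq C$, the last term is positive. This forces $K\cdot L=p_a(L)=0$ and $L\cdot(B-L)=1$. Thus (b) applies, a contradiction.
\end{proof}

\subsection{Existence of an adjoint curve}

\begin{prop}\label{prop:marked}
If $(S,B)$ is an $n$-marked pair and $n\geq5$, then $h^0(2K+B)\geq1$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:operations} we may assume that one of the conditions of Lemma~\ref{lem:reduction} holds. We first exclude the last two.

Consider case~(2). If $C$ is a fiber, then it is smooth and each $R_i$ has a horizontal component, so $n\leq3$. Otherwise the ruling induces a map of degree $m=C\cdot F\in\{1,2,3\}$ on the normalization of~$C$, with at most $2m-2$ ramification points. If this map is not ramified at $\gamma_i$, then $\gamma_i$ is smooth and transversal to the fiber, so $R_i$ has a horizontal component. Since $(B-C)\cdot F\leq3-m$, we obtain
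\[
n\leq(2m-2)+(3-m)\leq4.
\]

In case~(3), inequality~\eqref{eq:KBC} gives $(\deg B-3)\deg C\geq8$. Hence $\deg B=5$ and $\deg C\geq4$. If $C$ is a quartic, it has at most three singular branches and at most one $R_i$ is non-zero, so $n\leq4$. If $C$ is a quintic, all the $\gamma_i$ are singular. By the Riemann--Hurwitz formula, the dual of a rational plane curve of degree $d$ has degree $2d-2-\sum_\gamma(\operatorname{mult}\gamma-1)$, where $\gamma$ runs over the branches. Thus the dual of $C$ has degree at most~$3$, and its own dual has degree at most~$4$. This contradicts biduality.

Therefore $M$ is nef. Since $K$ is not pseudo-effective, $h^2(M)=h^0(K-M)=0$. The Riemann--Roch theorem yields
\begin{equation}\label{eq:RR}
h^0(M)\geq1+\frac{M\cdot(M-K)}2=1+\frac{M^2+M\cdot B}4\geq1.\qedhere
\end{equation}
\end{proof}

\begin{cor}\label{cor:effective}
With Notation~{\rm\ref{ntc:X}}, if $n\geq5$ then $h^0(X,2K+D)\geq1$ and $K+G$ is big.
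\end{cor}

\begin{proof}
If $X$ is not rational, then $h^0(2K)\geq1$ by Castelnuovo's criterion. If it is rational, let $\pi:X\to S$ be the contraction of $Q_1,\dots,Q_n$ and let $B:=\pi_*D$. Take as $\gamma_i$ the branch of $C$ at the triple point $\pi(Q_i)$, and as $R_i$ the sum of the other two components through this point. Then $(S,B)$ is an $n$-marked pair and $2K+D=\pi^*(2K+B)$, so Proposition~\ref{prop:marked} applies. The last assertion follows from $2(K+G)\geq(2K+D)+D$, since $D$ is big.
\end{proof}

\section{The number of cusps}\label{sec:bound}

We keep Notation~\ref{ntc:X}. In \S\ref{sec:model} and \S\ref{sec:estimates} we assume that $n\geq5$, and we write $p:=h^0(X,2K+D)\geq1$. We will describe the positive part of $K+G$ and bound its self-intersection from both sides. This almost determines the dual graph of~$D$.

\subsection{The log minimal model}\label{sec:model}

Since $K+G$ is big, the minimal model program for $(X,G)$ gives a birational morphism $\psi:X\to Z$ such that $(Z,G_Z)$, where $G_Z:=\psi_*G$, is divisorially log terminal and $K+G_Z$ is nef and big~\cite[\S3.7]{KM}. Such a pair has the local structure described in~\S\ref{sec:orb}. Over a singular point of $Z$ lying on $G_Z$, the exceptional divisor of the minimal resolution is a chain, met transversally at one end by the strict transform of~$G_Z$; see~\cite[\S4.1]{KM}.

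\begin{prop}\label{prop:model}
The following properties hold.
\begin{enumerate}
\item The morphism $\psi$ contracts exactly $E$ and the maximal twigs of~$D$.
\item The surface $Y\setminus C$ has $s\leq1$ singular points. If $s=1$, the singular point is a quotient singularity and $E$ is the exceptional divisor of its minimal resolution.
\item If $s=0$, there is no $(-1)$-curve $L\not\subset D$ in $X$ with $L\cdot D\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Discrepancies strictly increase over the image of a contracted curve~\cite[Lemma~3.38]{KM}. Hence $\psi$ is an isomorphism over the nodes of $G_Z$, and $G_Z$ is a disjoint union of trees of rational curves. Let $b$ be their number; we have $b\geq1$ because $D$ is big. Let $\nu$ be the number of contracted curves not contained in~$G$, and let $s$ be the number of singular points of $Z\setminus G_Z$. Each contraction lowers the Euler characteristic by one, and $G$ has $e(X)-2$ components, so
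\[
e(Z\setminus G_Z)=2-\nu-b.
\]
By Theorem~\ref{thm:langer},
\[
0<(K+G_Z)^2\leq3e_{\orb}(Z,G_Z)\leq3\left(2-\nu-b-\frac s2\right).
\]
Thus $\nu=0$, $b=1$ and $s\leq1$. In particular $E$ is contracted and $Z\setminus G_Z\cong Y\setminus C$.

The morphism $\psi$ factors through the minimal resolution $X_1$ of~$Z$. The image of $G$ in $X_1$ has simple normal crossings, and all the exceptional curves of $X\to X_1$ lie in~$G$. If $X\neq X_1$, the last of them is a $(-1)$-curve meeting at most two other components of~$G$, contrary to~\eqref{eq:minimal}. So $X=X_1$. This proves~(2) and shows that the contracted part of $D$ is a union of twigs.

Suppose that a maximal twig is not entirely contracted. Let $\Gamma$ be its first surviving component and $d\geq1$ the determinant of the part preceding~$\Gamma$. By adjunction, $(K+G_Z)\cdot\Gamma=-2+1+(1-\frac1d)<0$. This is impossible, and (1) follows.

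Let $L$ be as in~(3). Then
\[
0\leq\psi^*(K+G_Z)\cdot L=-1+D\cdot L-\sum_TN_T\cdot L,
\]
where $T$ runs over the maximal twigs. Hence $D\cdot L=1$ and $L$ is disjoint from the twigs. Contracting $L$ in $Z$ gives a pair as in~\S\ref{sec:orb} whose log canonical divisor pulls back to $K+G_Z$, and is therefore nef and big. Its orbifold Euler number is $e(Z\setminus G_Z)-e(\CC)=0$. This contradicts Theorem~\ref{thm:langer}.
\end{proof}

From now on, $T$ runs over the maximal twigs of $D$, and $t$ denotes their number. By Proposition~\ref{prop:model}, the nef and big divisor $P:=\psi^*(K+G_Z)$ has the form
\begin{equation}\label{eq:P}
P=K+D-\sum_TN_T+A,
\end{equation}
where $A$ is supported on~$E$. Either $A=0$, or all its coefficients along $E$ lie in $(0,1)$. The second case occurs when $s=1$ and the singular point is not a Du Val point.

\subsection{Three estimates for the positive part}\label{sec:estimates}

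The first two estimates follow the method of~\cite{OZ,Tono,PalkaCN}.

\begin{lem}\label{lem:lower}
One has
\begin{align}
P^2&\geq p-2-s+\sum_T\frac{q_T}{d_T},\label{eq:first}\\
2P^2&\geq t-2-\sum_T\frac1{d_T}.\label{eq:second}
\end{align}
\end{lem}

\begin{proof}
Put $G':=D+\lceil A\rceil$, so that $\lceil P\rceil=K+G'$. The divisor $G'$ consists of at most $1+s$ disjoint rational trees, and hence $G'\cdot(K+G')\geq-2-2s$. By the Kawamata--Viehweg vanishing theorem, $2K+G'$ has no higher cohomology. Therefore
\[
p\leq h^0(2K+G')=1+(K+G')^2-\frac{G'\cdot(K+G')}2\leq(K+G')^2+2+s.
\]
The divisors $P$, $\lceil A\rceil-A$ and $N_T$ are pairwise orthogonal and their sum is $K+G'$. By~\eqref{eq:bark}, $(K+G')^2\leq P^2-\sum_Tq_T/d_T$. This proves~\eqref{eq:first}.

Since $P$ is nef and $2K+D$ is effective,
\[
0\leq P\cdot(2K+D)=2P^2-P\cdot D.
\]
By \eqref{eq:P} and~\eqref{eq:bark}, $P\cdot D=-2+\sum_T(1-1/d_T)$, which proves~\eqref{eq:second}.
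\end{proof}

The effectivity of $2K+D$ also allows us to lower the coefficients of the boundary in Theorem~\ref{thm:langer} as far as~$\frac12$. Let $\mathcal T_i$ be the set of maximal twigs attached to $Q_i$, and let $\mathcal T:=\bigcup_i\mathcal T_i$.

\begin{lem}\label{lem:upper}
One has the strict inequality
\begin{equation}\label{eq:third}
4P^2+n+\sum_{T\in\mathcal T}\frac{q'_T-2}{d_T}<12-6s.
\end{equation}
\end{lem}

\begin{proof}
All self-intersections in this proof are computed in~$Z$. Let $\varepsilon=\frac1m$, $m\geq2$, and
\[
\Delta:=G_Z-\frac12\sum_{i=1}^nQ_i-\varepsilon C.
\]
Since $K+\Delta\geq\frac12\psi_*(2K+D)$, a multiple of $K+\Delta$ is effective.

For a component $R$ of $G_Z$ put $\kappa(R):=(K+G_Z)\cdot R$. If $R$ meets $v$ other components of $D$ in~$X$, then
\[
\kappa(R)=v-2-\sum_{T\text{ attached to }R}\frac1{d_T}.
\]
Thus, if $R$ has coefficient $1-\beta$ in $\Delta$, the complement in $R$ of the nodes of $G_Z$ contributes $-\beta\kappa(R)$ to $e_{\orb}(Z,\Delta)$. Each node $C\cap Q_i$ contributes $\frac\varepsilon2$, and the other nodes contribute zero. Hence
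\[
e_{\orb}(Z,\Delta)\leq1-\frac s2-\frac12\sum_i\kappa(Q_i)-\varepsilon\kappa(C)+\frac{n\varepsilon}2.
\]
On the other hand, the curves $Q_i$ are pairwise disjoint and $Q_i\cdot C=1$, so
\[
(K+\Delta)^2=P^2-\sum_i\kappa(Q_i)+\frac14\sum_iQ_i^2-2\varepsilon\kappa(C)+n\varepsilon+\varepsilon^2C^2.
\]
Theorem~\ref{thm:langer} gives
\[
P^2+\sum_i\left(\frac{\kappa(Q_i)}2+\frac{Q_i^2}4\right)
+\varepsilon\left(\kappa(C)-\frac n2\right)+\varepsilon^2C^2\leq3-\frac{3s}2.
\]
As $n\geq5$, we have $\kappa(C)\geq n-2>\frac n2$. The sum of the two terms involving $\varepsilon$ is then positive for large~$m$. Finally,
\[
\kappa(Q_i)=1-\sum_{T\in\mathcal T_i}\frac1{d_T},\qquad
Q_i^2=-1+\sum_{T\in\mathcal T_i}\frac{q'_T}{d_T}.
\]
Substituting these values and multiplying by $4$ we obtain~\eqref{eq:third}.
\end{proof}

\begin{prop}\label{prop:shape}
One has $n=5$, $p=1$, $s=0$ and $D=C+T_1+\dots+T_5$. Each $T_i$ is a chain, formed by $Q_i$ and two maximal twigs. A maximal twig whose tip is a $(-2)$-curve has no other component.
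\end{prop}

\begin{proof}
Define the non-negative numbers
\[
w(T):=
\begin{cases}
(2q_T+q'_T-3)/d_T&\text{if }T\in\mathcal T,\\
(2q_T-1)/d_T&\text{otherwise.}
\end{cases}
\]
Adding twice~\eqref{eq:first} to~\eqref{eq:second} gives a lower bound for $4P^2$. Comparing it with~\eqref{eq:third} we find
\begin{equation}\label{eq:key}
2p+4s+t+n+\sum_Tw(T)<18.
\end{equation}
The divisor $D-Q_i$ has two connected components contained in $T_i$, and each of them contains a tip of~$D$. So $t\geq2n$, and $2p+t+n\geq17$. It follows from~\eqref{eq:key} that
\[
p=1,\qquad s=0,\qquad n=5,\qquad t=10,\qquad\sum_Tw(T)<1.
\]
Any additional connected component of $D-C$, or any additional branching in some $T_i$, would produce an eleventh tip. This proves the assertions about $D$ and~$T_i$, and shows that every maximal twig belongs to~$\mathcal T$.

Let $T=\Gamma_1+\dots+\Gamma_k$ be a maximal twig with $\Gamma_1^2=-2$ and $k\geq2$. Then
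\[
d_T=2q_T-\det(T-\Gamma_1-\Gamma_2)\leq2q_T-1,\qquad q'_T\geq2.
\]
Hence $w(T)\geq1$, which is impossible.
\end{proof}

\subsection{A K3 double cover}\label{sec:K3}

It remains to exclude the configuration of Proposition~\ref{prop:shape}. The last step of the argument is the one which bounds by $19$ the total Milnor number of a plane sextic with simple singularities~\cite{Persson}.

\begin{thm}\label{thm:main}
A rational cuspidal curve in a rational homology projective plane has at most four cusps.
\end{thm}

\begin{proof}
Assume that $n\geq5$, so that Proposition~\ref{prop:shape} holds. We define a morphism $\pi:X\to S$ onto a smooth surface as follows. Suppose that $Q_i$ meets a tip $\Gamma$ with $\Gamma^2=-2$, and let $R_i$ be its other neighbor in~$T_i$. Contract $Q_i$ and then~$\Gamma$. Now $R_i$ is simply tangent to $C$, a tacnode of the boundary. Its self-intersection has increased by $2$ and is still negative, since $T_i$ is negative definite. If $R_i$ has become a $(-1)$-curve and is the only remaining component of $T_i$, contract it too; this creates an ordinary cusp of~$C$. The other trees $T_i$ are left unchanged.

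Let $B:=\pi_*D$ and $M:=2K+B$. The singular points of $B$ are nodes, tacnodes and ordinary cusps, and $\pi$ is an isomorphism over their complement. The reduced boundary has multiplicity at most three at each center of $\pi$, so $2K+D\geq\pi^*M$. Since also $\pi_*(2K+D)=M$, we get $h^0(M)=p=1$.

We claim that $M$ is nef. If not, there is an irreducible curve $L$ with $M\cdot L<0$, and $L^2<0$ because $M$ is effective. In particular $K\cdot L\geq-1$. If $L\not\subset B$, then $L$ is a $(-1)$-curve with $L\cdot B\leq1$. It avoids the singular points of $B$, and its strict transform contradicts Proposition~\ref{prop:model}(3). If $L=C$, then $(K+B)\cdot C\geq n-2=3$, and $M\cdot C>0$. Any other component $L$ of $B$ is smooth and rational, so
\[
M\cdot L=K\cdot L-2+L\cdot(B-L).
\]
This is non-negative in each of the following cases, which cover all possibilities:
\begin{itemize}
\item $L=Q_i$, where $L\cdot(B-L)=3$;
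\item $L=R_i$, where either $L\cdot(B-L)=3$, or $L\cdot(B-L)=2$ and $L^2\leq-2$;
\item $L$ is a component of a twig of $D$, not affected by $\pi$. Either $L\cdot(B-L)=2$ and $L^2\leq-2$, or $L$ is a tip and $L^2\leq-3$ by Proposition~\ref{prop:shape}.
\end{itemize}
The claim is proved.

The divisor $2(K+B)=M+B$ is effective and non-zero, so $h^2(M)=h^0(-K-B)=0$. Since $q(S)=p_g(S)=0$, inequality~\eqref{eq:RR} holds on~$S$. Together with $h^0(M)=1$, it gives $M\cdot B=0$. As $M$ is nef and $B$ is big, $M$ is numerically trivial. Being effective, it is linearly equivalent to zero. Thus $B\in|-2K|$.

Let $\overline W\to S$ be the double cover branched along $B$ and determined by the line bundle~$-K$. It has Du Val singularities and trivial canonical class, and
\[
h^1(\mathcal O_{\overline W})=h^1(\mathcal O_S)+h^1(S,K)=0.
\]
Hence its minimal resolution $W$ is a K3 surface. Let $\mu$ be the number of exceptional curves of $W\to\overline W$. Since $S\setminus B\cong Y\setminus C$ has Euler characteristic one,
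\[
24=e(W)=e(S)+e(S\setminus B)+\mu=3+b_2(S)+\mu.
\]
The exceptional curves and the pull-backs of the divisors on $S$ span a sublattice of rank $b_2(S)+\mu=21$ of the N\'eron--Severi group of~$W$. This is impossible, because $h^{1,1}(W)=20$.
\end{proof}

By Remark~\ref{rem:cyclic} we obtain the result in the title.

\begin{cor}\label{cor:wpp}
An algebraic curve homeomorphic to $\PP^1$ in a weighted projective plane has at most four singular points. The same holds in any rational homology projective plane with cyclic quotient singularities, for instance in any projective toric surface of Picard number one.
\end{cor}

\begin{rem}
For $Y=\PP^2$ we recover \cite[Theorem~1.1]{KP}. Koras and Palka also prove that the plane curve with four cusps is unique up to projective equivalence. We have not considered the classification of the extremal curves.
\end{rem}

\section{Some extremal curves}\label{sec:examples}

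In this section we show that neither the bound in Corollary~\ref{cor:wpp} nor the hypothesis $b_2=1$ can be improved.

\subsection{Curves with four singular points}

Besides the classical quintic in $\PP^2$, a rational curve with four ordinary cusps in $\PP^2_{(1,1,2)}$ is constructed in~\cite[\S3.3]{ACM}. The following curves are the images of the quintic, which is the case $a=b=1$, under monomial birational maps.

\begin{prop}\label{prop:sharp}
Let $a\geq b\geq1$ be coprime. The closure $C$ of the curve
\[
\tau\longmapsto[1:u:v]=[1:\tau^2-\tau^{-1}:\tau^4+2\tau],\qquad\tau\in\CC^*,
\]
is a rational cuspidal curve in $\PP^2_{(1,a,b)}$ with exactly four singular points.
\end{prop}

\begin{proof}
Suppose that $\sigma\neq\tau$ have the same image. Comparing the values of $u$ and of $v-u^2=4\tau-\tau^{-2}$, we find $\sigma+\tau=-(\sigma\tau)^{-1}$ and $4(\sigma\tau)^3=1$. Then $(\sigma-\tau)^2=(\sigma\tau)^{-2}-4\sigma\tau=0$, a contradiction. The limits of the parametrization at $\tau=0$ and $\tau=\infty$ are $[0:1:0]$ and $[0:0:1]$, respectively. Hence $C$ is rational cuspidal.

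The derivatives $u'=(2\tau^3+1)/\tau^2$ and $v'=2(2\tau^3+1)$ have three common zeros, which give three singular points. The maximal ideal of $[0:0:1]$ is generated by the monomials $u^iv^{-j}$ with $j\geq1$ and $0\leq ai\leq bj$. Such a monomial vanishes at $\tau=\infty$ to order $4j-2i\geq2$, so this point is also singular. There are no others by Corollary~\ref{cor:wpp}.
\end{proof}

\subsection{Hirzebruch surfaces}

Moe constructed rational cuspidal curves with four cusps in the Hirzebruch surfaces $\FF_m$ and conjectured that there are none with more~\cite{Moe1,Moe2}. Our theorem gives the following case of her conjecture.

\begin{cor}
Let $C\subset\FF_m$, $m\geq1$, be a rational cuspidal curve which meets the negative section in at most one point. Then $C$ has at most four cusps.
\end{cor}

\begin{proof}
Contract the negative section. The image of $C$ in $\PP^2_{(1,1,m)}$ is rational cuspidal, and the cusps of $C$ map to distinct singular points of it.
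\end{proof}

The conjecture does not hold in general. In particular, Theorem~\ref{thm:main} fails for smooth surfaces with $b_2=2$.

\begin{prop}
The image of the morphism $\PP^1\to\PP^1\times\PP^1$ given by
\[
(u,v)=\left(\tau^3+\frac{2\tau}{\tau^2+1},\ \tau^3+\frac{2\tau}{\tau^2-1}\right)
\]
is a rational cuspidal curve with five cusps.
\end{prop}

\begin{proof}
One has
\[
u'=\frac{(3\tau^4+1)(\tau^2+2)}{(\tau^2+1)^2},\qquad
v'=\frac{(3\tau^4+1)(\tau^2-2)}{(\tau^2-1)^2}.
\]
The functions $u$ and $v$ have prime degree $5$ and different sets of critical points, so the morphism is birational onto its image. The image has bidegree $(5,5)$ and arithmetic genus~$16$. Each of the four roots of $3\tau^4+1$ gives a singular branch. At $\tau=\infty$ the function $1/u$ vanishes to order three, and
\[
\frac1u-\frac1v-\frac4{u^3}=12\tau^{-13}+O(\tau^{-15}).
\]
The corresponding branch has Puiseux pair $(3,13)$ and $\delta$-invariant~$12$. These five branches account for the whole arithmetic genus. Hence the curve has no other singular branch and no point with more than one branch.
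\end{proof}

\end{document}
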